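\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}\newcommand{\cX}{\mathcal X}\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cV}{\mathcal V}
\newcommand{\m}{\mathfrak m}\newcommand{\fa}{\mathfrak a}\newcommand{\fJ}{\mathfrak J}
\DeclareMathOperator{\ent}{ent}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\rk}{rk}

\title[Sieving the stars]{Sieving the stars: maximal orders among algebraic numbers, integers, and units of large degree}
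\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{arithmetic statistics, height, Mahler measure, squarefree sieve, geometry of numbers}

\begin{document}

\begin{abstract}
Bhargava, Shankar, and Wang proved Lenstra's prediction that a random algebraic integer of fixed degree generates a maximal order with probability $1/\zeta(2)$. Grizzard and Gunther asked for theorems on random algebraic numbers that hold when the degree and the Weil height grow at unrelated rates. We prove Lenstra's prediction in this strong sense over the base field $\QQ(i)$, along with its analogues for algebraic numbers and for units. The height may even stay fixed as the degree grows. This also gives an arithmetic Bertini theorem for $\PP^1_{\ZZ[i]}$ in balls of exponential radius. The main ingredient is a count of pairs of symmetric matrices, and hence of $2$-torsion ideal classes, that is uniform in the degree.
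\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Thanks to Northcott's theorem, one can choose an algebraic number of degree $d$ and absolute Weil height at most $\cH$ uniformly at random. For fixed $d$, the size of this sample space is well understood. Masser and Vaaler \cite{MV} found its asymptotics over any number field, building on the volume computations of Chern and Vaaler \cite{CV}. Barroero \cite{Bar} did the same for algebraic integers, and Grizzard and Gunther \cite{GG} for units over $\QQ$. The last two authors argued that a statement about a random element of $\overline\QQ$ should ideally hold whenever $\min\{d,\cH\}\to\infty$, with no relation imposed between the two parameters.

A basic question about an algebraic integer is whether it generates the full ring of integers of its field. Lenstra computed the local probabilities, whose product is $6/\pi^2$ (see \cite{ABZ}). The difficulty is to rule out very large square factors of the discriminant. Bhargava, Shankar, and Wang \cite{BSW1,BSW2} did so in each fixed degree, for monic polynomials ordered by a weighted height and for binary forms. They thereby proved the case $\PP^1_\ZZ$ of the arithmetic Bertini conjecture of Poonen \cite{Poo}.

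Much less is known when the degree grows. There is now a good theory of irreducibility and Galois groups (see \cite{BBK} and its references), but these are properties that small primes can certify. Maximality involves every prime. For fixed $\cH$ the discriminant has size about $\cH^{2d^2}$, whereas the Bertini theorem of X.~Wang \cite{Wang}, which is set in the framework of Charles \cite{Cha} and applies to all regular projective arithmetic varieties, controls only the primes up to $e^{\varepsilon d}$. The purpose of this paper is to control all of them, for the projective line over the Gaussian integers.

\subsection{Results}
Let $k=\QQ(i)$ and $\cO=\ZZ[i]$. For a primitive squarefree $f\in\cO[x]$, let $R_f$ be the ring of functions on the subscheme of $\PP^1_\cO$ cut out by the homogenization of $f$. If $f$ is the minimal polynomial of $\alpha$ over $\cO$, then $R_f$ is the order $R_\alpha=\cO[\alpha]\cap\cO[\alpha^{-1}]$ of $k(\alpha)$. For an algebraic integer this is just $\cO[\alpha]$. All implied constants below are absolute, as are $C$ and $c>0$, which may change from line to line.

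\begin{theorem}\label{main}
There are absolute constants $d_0$ and $\cH_0$ such that the following holds for all $d\ge d_0$ and $\cH\ge\cH_0$. Choose $\alpha$ uniformly from the algebraic numbers, the algebraic integers, or the units of degree $d$ over $k$ and height at most $\cH$. Then $R_\alpha$ is the ring of integers of $k(\alpha)$ with probability
\[
\frac1{\zeta_k(2)\zeta_k(3)}+O(d^{-1/2}),\qquad \frac1{\zeta_k(2)}+O(d^{-1/2}),\qquad\text{or}\qquad \frac{\zeta_k(3)}{\zeta_k(2)}+O(d^{-1/2}),
\]
respectively.
\end{theorem}

The three constants are roughly $0.570$, $0.664$, and $0.773$. They are the values $\zeta_X(3)^{-1}$ for $X=\PP^1$, $\mathbb A^1$, and $\mathbb G_m$ over $\cO$. The same proof removes the restriction on the primes from Wang's theorem for $\PP^1_\cO$, in the following form.

\begin{corollary}\label{bertini}
For $d\ge d_0$ and $\cH\ge\cH_0$, consider the binary forms $f$ of degree $d$ over $\cO$ with $\max_{|z|=1}|f(z,1)|\le\cH^d$. The proportion whose divisor is a regular subscheme of $\PP^1_\cO$ is $\zeta_k(2)^{-1}\zeta_k(3)^{-1}+O(1/d)$.
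\end{corollary}

These results rest on two counts of independent interest. Write $\mu(f)$ for the Mahler measure of $f$ and $\|f\|$ for its largest coefficient in absolute value.

\begin{theorem}\label{torsion}
For all $n\ge1$ and $M\ge1$ we have
\[
\sum_g\#\Pic(R_g)[2]\le M^{2n+4}\exp\big(Cn^{5/4}(n+\log M)^{3/4}\big),
\]
where $g$ runs over the irreducible elements of $\cO[x]$ of degree $n$ with $\mu(g)\le M$.
\end{theorem}

Thus the average size of the $2$-torsion is $\cH^{o(n^2)}$ when $M=\cH^n$ and $\min\{n,\cH\}\to\infty$.

\begin{theorem}\label{tail}
Let $d$ and $\cH$ be sufficiently large, and let $T=\cH^d$. Call a maximal ideal $\m\subset\cO[x]$ \emph{large} if it contains no nonzero polynomial of degree at most $d/100$ and Mahler measure at most $T^{1/100}$. Then at most $T^{(2-c)d}$ irreducible $f\in\cO[x]$ of degree $d$ with $\|f\|\le T$ lie in the square of a large ideal.
\end{theorem}

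\begin{remark}
We have not proved Theorem \ref{main} over $\QQ$, nor for $\cH$ close to $1$. The base field enters in an essential way in Lemma \ref{chain}, where we use that $-1$ is a square.
\end{remark}

\subsection{Methods}
If $f$ is the minimal polynomial of $\alpha$, then $\mu(f)=H(\alpha)^d$. The order $R_f$ is maximal unless $f\in\m^2$ for some closed point $\m$ of $\PP^1_\cO$. So we must sieve the lattice points in a slice of a star body by all such points $\m$.

To handle a large $\m$, we choose a polynomial $g\in\m$ that is as small as possible. In $R_g$, the ideal generated by $f$ is $\m^2$ times a small cofactor. As in a classical descent, the cofactor determines the class of $\m$ up to $2$-torsion, and so Theorem \ref{torsion} yields Theorem \ref{tail}.

Following Wood \cite{W2}, we attach to each $2$-torsion class a pencil of symmetric $n\times n$ matrices. For fixed $n$ such pencils have been counted by reduction theory \cite{BGW,HSV}. Our version of that count (Corollary \ref{crude}) loses a factor $n^{Cn^2}$, which swamps the main term $\cH^{2n^2}$ unless $\cH$ exceeds a power of $n$. The main new idea is to trade rank for height. We find a short isotropic chain of vectors in the pencil and pass to the associated subquotient. This lowers $n$ and raises $\log M$, while their product is unchanged to first order. Each step still loses a factor $n^{Cn}$, but it lowers the rank by much more than $\log n$, so the total loss is small. Eventually we reach the range where reduction theory is efficient.

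The paper is arranged as follows. In Section \ref{starsec} we cut the slices into cubes. Section \ref{countsec} collects facts on lattices. Sections \ref{cuspsec} and \ref{ranksec} count pencils, and Sections \ref{torsec} and \ref{tailsec} deduce Theorems \ref{torsion} and \ref{tail}. Section \ref{smallsec} treats the remaining ideals and the reducible polynomials, and Section \ref{finalsec} completes the sieve.

\section{The unit star body}\label{starsec}

Here and in Sections \ref{tailsec}--\ref{finalsec}, both $d$ and $\cH$ are large and $T=\cH^d$. Any factor $C^d$ is then a tiny power of $T$. We use freely that $2^{-d}\|f\|\le\mu(f)\le\sqrt{d+1}\,\|f\|$ when $\deg f\le d$.

The polynomials relevant to Theorem \ref{main} have the form $f=f_*+x^\epsilon F$ with $\deg F\le g$, where
\begin{equation}\label{slices}
(f_*,\epsilon,g)=(0,0,d),\quad (x^d,0,d-1),\quad\text{or}\quad(x^d+u,1,d-2)\ \text{ with }u\in\cO^\times.
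\end{equation}
Let $\mathcal S(T)=\{F\in\CC^{g+1}:\mu(f)\le T\}$. As in \cite{GG}, we compare this slice with a dilate of the star body $\cU_g=\{F:\mu(F)\le1\}$. Tile $\CC^{g+1}$ by half-open cubes with vertices in $\cO^{g+1}$ and side $\lfloor T^{1/2}\rfloor$.

\begin{proposition}\label{cubes}
The cubes contained in $\mathcal S(T)$, and also the cubes meeting $\mathcal S(T)$, have total volume $(1+O(d^{-1/2}))\vol(T\cU_g)$.
\end{proposition}

For $F$ of degree $g$ with discriminant $\Delta(F)\ne0$, put $L(F)=\log(\mu(F)^{2g-2}/|\Delta(F)|)$. The following lemma uses the familiar link between discriminants and the equidistribution of roots.

\begin{lemma}\label{cont}
Suppose $T^{9/10}\le\mu(F)\le T^2$ and $L(F)\le L$, where $L\ge(\log T)^{9/8}$. If $\deg u\le d$ and $\|u\|\le2T^{1/2}$, then
\[
|\log\mu(x^\epsilon F+u)-\log\mu(F)|\ll\min\{L/\log T,\ L^3/(\log T)^5\}.
\]
\end{lemma}

\begin{proof}
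Let $\alpha_j$ be the roots of $F$. Let $a_j$ be whichever of $\alpha_j$ and $1/\bar\alpha_j$ lies in the closed unit disk, and put $s_m=\sum_ja_j^m$ and $r=1-d^{-8}$. We have
\[
\frac{|\alpha_j-\alpha_l|}{\max\{1,|\alpha_j|\}\max\{1,|\alpha_l|\}}\le|1-a_j\bar a_l|\le r^{-1}|1-ra_j\bar a_l|,
\]
so $\sum_mr^m|s_m|^2/m=-\sum_{j,l}\log|1-ra_j\bar a_l|\le L+O(d\log d)\ll L$. Using H\"older's inequality for $m\le d^8$, and $|s_m|\le d$ beyond that, we see that $(s_m/m)$ has $\ell^{8/7}$ norm $O(L^{1/2})$. On the unit circle, $\log|F|-\log\mu(F)=-\operatorname{Re}\sum\bar s_mz^m/m$. By Hausdorff--Young this function has $L^8$ norm $O(L^{1/2})$.

Therefore the part of the circle where $|F|<T^{3/4}$ has measure $\beta\ll(L/\log^2T)^4$. Off this set, the logarithms of $|F|$ and $|x^\epsilon F+u|$ differ by $O(dT^{-1/4})$. Both logarithms have $L^4$ norm $O(\log T)$, as one sees by factoring, so the set itself contributes $O(\beta^{3/4}\log T)$. This gives the second bound, and the first follows from $\beta^{3/4}\le\beta^{1/4}$.
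\end{proof}

\begin{proof}[Proof of Proposition \ref{cubes}]
Let $\mathcal A$ be the set of $F$ with $\mu(x^\epsilon F+u_1)\le T<\mu(x^\epsilon F+u_2)$ for some $u_1,u_2$ as in the lemma. It contains the symmetric difference of $\mathcal S(T)$ and $T\cU_g$, and every cube meeting both $\mathcal S(T)$ and its complement. So it suffices to bound $\vol\mathcal A$. Note that $C^{-d}T\le\mu(F)\le C^dT$ on $\mathcal A$.

By Lemma \ref{cont}, the points of $\mathcal A$ with $L(F)\le(\log T)^{9/8}$ satisfy $|\log(\mu(F)/T)|\ll(\log T)^{-13/8}$. By homogeneity they have relative volume $O(d^{-5/8})$.

For the others, write $F=a\prod(x-\alpha_j)$. Lebesgue measure becomes $|a|^{2g}\prod_{j<l}|\alpha_j-\alpha_l|^2\,da\,d\alpha/g!$. Integrating over $a$, and using $\int_\CC\max\{1,|\alpha|\}^{-4}\,d\alpha=2\pi$, we get
\[
\vol\{F:\mu(F)\le Te^x,\ L(F)\ge L\}\le C^de^{2(g+1)x-L}\,T^{2g+2}/g!.
\]
Since $\cU_g$ contains the Euclidean unit ball, $T^{2g+2}/g!\le\vol(T\cU_g)$. On the part of $\mathcal A$ where $L\le L(F)<L+1$, the lemma lets us take $x\ll L/\log T$, so that $2(g+1)x\le L/2$. Summing over $L\ge(\log T)^{9/8}$ finishes the proof.
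\end{proof}

\section{Counting principles}\label{countsec}

A \emph{lattice} is a free $\cO$-module $E$ of finite rank, with a Hermitian norm on $E\otimes\CC$. Sublattices, torsion-free quotients, duals, and tensor products get the induced norms. ``Spanned'' means spanned over $k$, and a \emph{contraction} is a linear map of norm at most $1$. Let $\omega(E)$ be half the logarithm of the Gram determinant, so the covolume of $E$ is $e^{2\omega(E)}$. This quantity is additive in exact sequences, and it does not increase on passing to the image under an injective contraction. If $F\subset E$ is saturated, its annihilator $F^\perp\subset E^\vee$ has $\omega(F^\perp)=\omega(F)-\omega(E)$.

We use the canonical filtration of Stuhler and Grayson \cite{Gra}. The \emph{slopes} $\tau_1\le\dots\le\tau_r$ of $E$ are those of the lower convex hull of the points $(\rk F,\omega(F))$, $F\subset E$. Its vertices give sublattices $E_{<u}\subset E_{\le u}$, which are respected by contractions. The slopes of $E^\vee$ are the $-\tau_j$, and $(E^\vee)_{<-u}=(E_{\le u})^\perp$. We define the \emph{depth} of $E$ by
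\[
U(E)=\max_{F\subset E}\,(-\omega(F))=\sum_j\max\{0,-\tau_j\}.
\]

\begin{lemma}\label{lattice}
Let $E$ have rank $r$.
\begin{enumerate}
\item[(i)] If no nonzero vector of $E^\vee$ is shorter than $\ell$, then $E$ is spanned by vectors of length at most $2r/\ell$. Also, $E$ has independent vectors of lengths at most $2re^{\tau_j}$, $1\le j\le r$.
\item[(ii)] At least $(\rho/Cr)^{2r}e^{-2\omega(E)}$ points of $E$ have length at most $\rho$. If these points span, there are at most $(Cr\rho)^{2r}e^{-2\omega(E)}$ of them. Dilating a symmetric convex body by $s\ge1$ multiplies the number of lattice points in it by at most $(5s)^{2r}$.
\item[(iii)] For $\rho\ge1$, a subvariety of $E\otimes\CC$ of dimension at most $j$ and total degree $\Delta$ contains at most $\Delta(Cr\rho)^{2j}e^{2U(E)}$ points of $E$ of length at most $\rho$.
\item[(iv)] If $E$ has independent vectors of lengths $\ell_1,\dots,\ell_r$, then for all $z$ and $n>0$,
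\[
\sum_{v\in E+z}e^{-\pi n|v|^2}\le n^{-r}e^{-2\omega(E)}\prod_jC\max\{1,n\ell_j^2\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion of (i) is Banaszczyk's transference theorem \cite{Ban}, and the second follows by applying it to $E_{\le\tau_j}$. Part (ii) consists of the usual volume and covering arguments. For (iii), take as coordinates the vectors that (i) provides in $E^\vee$. On each component, fix the value of a nonconstant coordinate and induct on the dimension. For (iv), use Poisson summation. The dual lattice has a basis whose Gram--Schmidt lengths are at least the $1/\ell_j$, and we bound the dual sum one coordinate at a time.
\end{proof}

Give the space $\mathrm{GL}_n(\cO)\backslash\mathrm{GL}_n(\CC)$ of lattices of rank $n$ the measure $n^{n^2}|\det g|^{-2n}dg$. It is invariant under scaling. The norms that lie between a given norm and its double have measure at least $C^{-n^2}$ in $\mathrm{GL}_n(\CC)$. The lattices with $\omega$ in a given unit interval have measure at most $(2n)^{Cn^2}$, by the classical volume formula.

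\begin{lemma}[Unfolding]\label{unfold}
Consider lattices of rank $n$ equipped with a flag whose graded pieces $E_b$ have ranks $n_b$, where smaller indices correspond to smaller sublattices. The induced measure on such objects is the product of the measures of the $E_b$, the uniform probability measure on extensions, and the density
\[
\gamma\exp\Big(2\sum_{b<b'}\big(n_{b'}\omega(E_b)-n_b\omega(E_{b'})\big)\Big),\qquad\text{where}\quad\gamma=n^{\sum_{b<b'}n_bn_{b'}}e^{O(n(n-\max n_b))}.
\]
\end{lemma}

\begin{proof}
This is the Iwasawa decomposition of Haar measure. Integrating a Gaussian shows that $\gamma=v_n/\prod v_{n_b}$, where $v_n=n^{n^2}2^n\pi^{n(n+1)/2}/\prod_{j<n}j!$. The estimate follows from $\log(v_n/v_{n-1})=n\log n+O(n)$.
\end{proof}

In particular, stretching the norm by $e^s$ in the direction of a marked vector of $E$ multiplies the measure by $e^{2(n-1)s}$. Stretching it by $e^s$ in the direction orthogonal to the kernel of a marked vector of $E^\vee$ multiplies the measure by $e^{-2(n-1)s}$.

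\section{Counting pencils: the cusp}\label{cuspsec}

A \emph{pencil} is a lattice $\Lambda$ together with two symmetric $\cO$-linear contractions $A,B:\Lambda\to\Lambda^\vee$, which we also view as bilinear forms. It has \emph{corank at most $\kappa$} if $\dim\ker(sA+s'B)\le\kappa$ for all nonzero $(s,s')\in\CC^2$. We always take $\kappa\ge1$. It is \emph{reduced} if $\det A\ne0$ and $\det(xA-B)$ has simple roots, in which case we may take $\kappa=1$.

The \emph{mass} of a set $\cX$ of pencils of rank $n$ is the integral over $\Lambda$ of the number of $(A,B)$ with $(\Lambda,A,B)\in\cX$. We write $\ent\cX$ for half its logarithm. The goal of this section and the next is the following.

\begin{theorem}\label{pencils}
For $Y\ge0$, the reduced pencils of rank $n$ with $\omega(\Lambda)\le Y$ satisfy
\[
\ent\le2(n+1)Y+Cn^{5/4}(n+Y)^{3/4}.
\]
\end{theorem}

\subsection{Slopes and types}
For $u\ge0$, let $N_\pm(u)$ be the number of slopes of $\Lambda$ with $\pm\tau_j>u$. Put $D=N_+-N_-$, so that $\int_0^\infty D=\omega(\Lambda)$.

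\begin{lemma}\label{profile}
We have $D\ge-\kappa$, and $\int_0^uD\le\omega(\Lambda)+U(\ker A)$ for all $u\ge0$. For a reduced pencil, $D\ge0$, and $D(u)\ge1$ whenever $N_+(u)>0$.
\end{lemma}

\begin{proof}
Both $A$ and $B$ map $S=\Lambda_{<-u}$ into $S_1=(\Lambda^\vee)_{<-u}$. These have ranks $N_-(u)$ and $N_+(u)$, so $D(u)\ge-\dim\ker A$. We have $\omega(S)\ge\omega(AS)-U(\ker A)$ and $\omega(S_1)\le\omega(AS)-u(N_+(u)-\rk AS)$. Hence
\[
\int_u^\infty D=\omega(S)-\omega(S_1)-uD(u)\ge-U(\ker A).
\]
Finally $S\subset S_1^\perp$. So if the ranks of $S$ and $S_1$ agree, then $\det(xA-B)$ is divisible by the square of the determinant of $xA-B:S\to S_1$.
\end{proof}

Two pencils have the same \emph{type} if their functions $N_\pm$ agree at the integers. Within a type we compute as if the slopes were rounded away from zero to integers. This changes integrals of $D$ by $O(n)$ and our bounds for $\ent$ by $O(n^2)$.

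Fix a type, write $y=\omega(\Lambda)$, and choose integers $w\ge1$ and $u_0\in[w,2w)$. The \emph{cuts} $u_a=u_0+aw$, $a\ge0$, give a flag in $\Lambda$. Its graded piece $E_0$ carries the slopes in $[-u_0,u_0]$, and $E_{\pm(a+1)}$ carries those with $\pm\tau_j\in(u_a,u_{a+1}]$. Let $m_a^\pm$ be the rank of $E_{\pm(a+1)}$, and put
\[
m_a=m_a^++m_a^-,\qquad D_a=D(u_a),\qquad I_a=\int_{u_a}^{u_{a+1}}D,\qquad\kappa_a=\kappa+|D_a|+|D_{a+1}|.
\]
We include the index $a=-1$, with $m_{-1}=\rk E_0$ and $u_{-1}=D_{-1}=0$.

The forms vanish on $\Lambda_{<-u}\times\Lambda_{\le u}$. They therefore induce a pencil $K_{-1}$ on $E_0$, and for $a\ge0$ a pair of contractions $K_a:E_{-a-1}\to E_{a+1}^\vee$. By the snake lemma, every nonzero member of $K_a$ has kernel and cokernel of dimension $O(\kappa_a)$. Given a set $\cX$ of pencils of our type, define the mass of the $K_a$ that arise in the same way as for pencils, integrating over both lattices when $a\ge0$. Define the \emph{excess}
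\[
X_a=\ent\{K_a\}-2\sum(\tau_j+\tau_l),
\]
where the sum runs over the matrix positions of $K_a$ (with $j\le l$ if $a=-1$). Counting all contractions by Lemma \ref{lattice} gives
\begin{equation}\label{trivial}
X_a\le Cm_a^2(w+\log2n).
\end{equation}

\begin{lemma}\label{flag}
Let $\nu$ be the number of $j$ for which $|\tau_j|$ is within $C\log2n$ of a cut. Then
\begin{align*}
\ent\cX\le{}&ny+m_{-1}I_{-1}+\sum_{a\ge0}\Big(m_a^+(I_a+2u_a)+u_a(D_a^2-D_{a+1}^2)\Big)+\sum_{a\ge-1}X_a\\
&+O\Big(n^2+n\nu\log2n+(w+\log2n)\sum_{a\ge-1}m_a\kappa_a\Big).
\end{align*}
\end{lemma}

\begin{proof}
Apply Lemma \ref{unfold} to the flag. Once the $K_a$ and the extension are fixed, we must count the blocks of $A$ and $B$ in the positions $(b,b')$ with $b+b'>0$. With respect to the orthogonal splitting of the flag, such a block lies in a translate of $E_b^\vee\otimes E_{b'}^\vee$, or of its symmetric part if $b=b'$. The translate depends only on the blocks with smaller $b+b'$.

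A contraction has squared Hilbert--Schmidt norm at most $n$. So, at the cost of a factor $C^{n^2}$, we may weight each block by $e^{-\pi n|\cdot|^2}$ and sum using Lemma \ref{lattice}(i) and (iv). The factors $\max\{1,n\ell^2\}$ are at most $(2n)^C$. They exceed $1$ only at positions with $0<\tau_j+\tau_l\le C\log2n$, of which there are $O(n\nu)$. The powers of $n$ from Lemmas \ref{lattice}(iv) and \ref{unfold} have total exponent
\[
\sum_bn_b\Big(\sum_{b'<b}n_{b'}-\sum_{b'>-b}n_{b'}\Big)+O(n)=O\Big(\sum m_a\kappa_a\Big).
\]

Apart from $\sum X_a$, what remains is a linear form in the slopes. It is the sum of $2(\tau_j+\tau_l)$ over the positions $j\le l$ with $b+b'\ge0$, minus the sum of $\tau_l-\tau_j$ over the pairs $j<l$ in different pieces. The coefficient of a slope of $E_{-a-1}$, $E_0$, or $E_{a+1}$ is, respectively,
\[
n+2D_a+m_a^-,\qquad n+2+2D_0+m_{-1},\qquad n+2+2D_{a+1}+m_a^+.
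\]
The terms $n$ contribute $ny$. The slopes of $E_0$ sum to $I_{-1}-u_0D_0$. Write each slope of $E_{\pm(a+1)}$ as $\pm u_a$ plus a remainder of size at most $w$. Since $m_a^+-m_a^-=D_a-D_{a+1}$, the terms $\pm u_a$ contribute $u_a(D_a^2-D_{a+1}^2+2m_a^+)$. The remainders sum to $I_a-wD_{a+1}$, so they contribute $m_a^+I_a+O(wm_a\kappa_a)$.
\end{proof}

\begin{corollary}\label{crude}
The reduced pencils of rank $n$ with $\omega(\Lambda)\le Y$ satisfy $\ent\le2(n+1)Y+O(n^2\log2n+n\log(Y+2))$.
\end{corollary}

\begin{proof}
By Lemma \ref{profile} all slopes lie in $[-Y,Y]$, so there are at most $(Y+2)^{Cn}$ types. Take $w=u_0=1$. Then $|I_a|\le n$, and Lemma \ref{flag} and \eqref{trivial} give $ny+\sum_{u\ge1}(D(u)^2+2N_+(u))+O(n^2\log2n)$. In each nonzero term $1\le D\le n$, so $D^2+2N_+\le D^2+D+n\le(n+2)D$.
\end{proof}

\subsection{Making a pencil reduced}

\begin{lemma}\label{heal}
Let $m$ be large and $w\ge\log^3m$. Let $\cX$ consist of pencils of rank $m$ and corank at most $\kappa$, with slopes in $[-2w,3w]$ and $\omega(\Lambda)\le Y$. Then $\ent\cX\le\ent\cX'+O(\kappa mw)$, where $\cX'$ is the set of reduced pencils of rank $m$ with $\omega(\Lambda)\le Y+O(\kappa w+m)$ and $U(\Lambda)\le2mw$.
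\end{lemma}

\begin{proof}
We may assume $\kappa\le m$. The kernels of the members of the pencil sweep out a cone of dimension at most $\kappa+1$. So generic linear forms $\lambda_0,\dots,\lambda_\kappa$ have no common nontrivial zero on it. Consider
\[
\det\Big(xA-B+\sum_l(a_lx-b_l)\,\lambda_l\otimes\lambda_l\Big).
\]
At each $x\in\PP^1(\CC)$ this is a nonzero polynomial in the $a_l$ and $b_l$: perturb slightly, using a subset of the $\lambda_l$ that restricts to a basis of the dual of the kernel. It has degree at most one in each $a_l$ and $b_l$. A repeated factor would thus involve $x$ alone, which we have just excluded. So the generic perturbation is reduced.

Being reduced is the nonvanishing of a polynomial of degree $O(m^2)$ in the parameters, and $\Lambda^\vee$ is spanned by vectors of length at most $2me^{2w}$. We can therefore achieve it with integers $|a_l|,|b_l|\le m^C$ and nonzero $\lambda_l\in\Lambda^\vee$ of length at most $e^{3w}$. For each $l$ in turn, stretch by $e^{4w}$ the direction orthogonal to $\ker\lambda_l$. Then double the norm. The perturbed forms are now contractions, and we have a member of $\cX'$.

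The measure has changed by a factor $e^{O(\kappa mw)}$. The new dual lattice has depth $O(mw)$, and the $\lambda_l$ lie in its unit ball. So by Lemma \ref{lattice}(iii) the construction is at most $e^{O(\kappa mw)}$-to-one.
\end{proof}

\subsection{Reduction to shallow pencils}
Put
\[
p=p(n)=\lceil\exp((\log n)^{5/6})\rceil,\qquad\Psi(n,Y)=n^{5/4}Y^{3/4}.
\]
Thus $p=n^{o(1)}$, but $p$ exceeds every fixed power of $\log n$. Call a pencil of rank $n$ \emph{shallow} if $U(\Lambda)\le n\sqrt{p}$. In the next section we prove the following by induction, for suitable constants $t_0$ and $C_0$.

\medskip
\noindent$(\mathrm S_n)$\quad\emph{For $Y\ge t_0n$, the shallow reduced pencils of rank $n$ with $\omega(\Lambda)\le Y$ satisfy $\ent\le2(n+1)Y+C_0\Psi(n,Y)$.}
\medskip

\noindent Until then, implied constants do not depend on $t_0$ or $C_0$. We write
\[
t=Y/n,\qquad\delta=t^{-1/4},\qquad\text{so that}\quad\Psi(n,Y)=\delta nY.
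\]

\begin{proposition}\label{cusp}
Let $n$ be large, let $t_0\le t\le3(\log n)^{4/3}$, and assume $(\mathrm S_m)$ for all $m\le n$. Let $\cX$ consist of pencils of rank $n$ with $\omega(\Lambda)=y+O(1)$ and $\omega(\Lambda)+U(\ker A)\le Y$. Suppose either that all of them are reduced, or that all have corank at most $\kappa=O(\delta n/p)$ and depth $O(\delta npt)$. Then
\[
\ent\cX\le ny+nY+(1+O(\delta^2))\,C_0\Psi(n,Y)+O(t_0\delta^2nY).
\]
\end{proposition}

\begin{proof}
There are $n^{O(n)}$ types, so fix one. Put $\varepsilon=\delta^2$, and note that $n^2\le\varepsilon nY$. In the second case we have
\begin{equation}\label{kU}
\kappa\sum_j|\tau_j|=O(\varepsilon nY).
\end{equation}

\emph{Choosing the cuts.} Let $w_1=\exp((\log n)^{3/4})$. We claim that there are $w\in[\log^3n,w_1]$ and $u_0$ with
\begin{equation}\label{cuts}
\nu\le n/\log n\qquad\text{and}\qquad w\sum_a(m_a\kappa_a+D_a^2)=O(\varepsilon nY).
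\end{equation}
Let $N=N_++N_-$, extended by $n$ on the negative axis. Let $u^*$ be the least integer with $N(u^*)\le\varepsilon n$, and call an integer $u\ge0$ \emph{low} if $u\le u^*+2w_1$. Put $\varphi(u)=\min\{\varepsilon n,N(u-w_1)\}$. By Lemma \ref{profile}, the partial sums of $D$ are at most $O(Y)$. Moreover $|D|=D$ in the reduced case, and $|D|\le D+2\kappa$ in the other. Partial summation and \eqref{kU} give
\[
\sum_{u\text{ low}}|D(u)|=O(Y),\qquad\sum_{u\ge0}|D(u)|\varphi(u)=O(\varepsilon nY).
\]
Consider $w=2^j\lceil\log^3n\rceil$ for $1\le j\le J$, where $J=\lceil C/\varepsilon\rceil$. These are all less than $w_1$. For one of them, at most $w/10$ low integers have $|D(u)|>\varepsilon Y/w$, since otherwise the first sum would be at least $J\varepsilon Y/20$.

Now choose $u_0$ at random. With probability at least $9/10$, every low cut has $|D_a|\le\varepsilon Y/w$. By Markov's inequality we can also arrange that $\nu\le n/\log n$, that $\sum|D_a|=O(Y/w)=O(n)$ over the low cuts, and that $w\sum_a|D_a|\varphi(u_a)=O(\varepsilon nY)$. At a cut that is not low, both $m_{a-1}+m_a$ and $|D_a|$ are at most $\varphi(u_a)$. Since also $w\kappa n=O(\varepsilon nY)$, this proves \eqref{cuts}.

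\emph{Bounding the excesses.} The indices with $m_a\le n/w$ contribute $O(n^2)$ to $\sum X_a$, by \eqref{trivial}. Suppose $m=m_a>n/w$. Then the pencils produced by Lemma \ref{heal} are shallow. So that lemma and $(\mathrm S_m)$ show that the pencils of rank $m$ and corank $O(\kappa_a)$, with slopes in $[-2w,3w]$ and $\omega\le I_a+O(w\kappa_a+m)$, satisfy
\begin{equation}\label{piece}
\ent\le2(m+1)I_a+\mathcal E_a,\qquad\mathcal E_a=C_0\Psi(m,Y_a)+O(wm\kappa_a+t_0m^2).
\end{equation}
Here $Y_a=\max\{t_0m,\ I_a+O(w\kappa_a+m)\}$, and we have used that $I_a\ge-2w\kappa$. This gives $X_{-1}\le\mathcal E_{-1}$ at once.

For $a\ge0$, rescale $E_{-a-1}$ and $E_{a+1}$ by reciprocal factors so that their slopes lie in $[-2w,-w)$ and $(w,2w]$. This does not change $X_a$. Call the resulting values of $\omega$ respectively $\omega^-$ and $\omega^+$, so that $\omega^-+\omega^+=I_a+O(w\kappa_a+m)$. Write $m^\pm$ for $m^\pm_a$. On any extension of the second lattice by the first, complete $K_a$ to a pair of symmetric forms by choosing two contractions as the last diagonal blocks. The lattice of such blocks is spanned by vectors of length at most $e^{-w}$. Comparing volumes, the number of choices is at least $C^{-m^2}m^{-m^+(m^++1)}e^{4(m^++1)\omega^+}$.

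After doubling the norm we obtain a pencil to which \eqref{piece} applies, and its canonical filtration recovers the flag. So by Lemma \ref{unfold},
\[
\ent\{K_a\}+m^+\omega^--m^-\omega^++2(m^++1)\omega^+\le2(m+1)I_a+\mathcal E_a.
\]
Up to errors absorbed in $\mathcal E_a$, this says $\ent\{K_a\}\le3m^+I_a$. The sum subtracted in the definition of $X_a$ is $2(m^+\omega^-+m^-\omega^+)$, which is $2m^+I_a$ up to such errors. Thus $X_a\le m_a^+I_a+\mathcal E_a$.

\emph{Summing.} Lemma \ref{flag} and \eqref{cuts} now give
\[
\ent\cX\le ny+m_{-1}I_{-1}+\sum_{a\ge0}2m_a^+(I_a+u_a)+C_0\sum_a\Psi(m_a,Y_a)+O(t_0\varepsilon nY).
\]
When $m_a>0$, Lemma \ref{profile} gives $I_a+u_a\le Y+O(n)$ in the reduced case, and $I_a+u_a\le Y+O(n)+2\kappa u_a$ in the other. By \eqref{kU} and \eqref{cuts}, both $I_a+u_a$ and $Y_a$ are then at most $Y+z_a$, where $z_a\ge0$ and $\sum m_az_a=O(\varepsilon nY)$. Next, $m_{-1}+2\sum m_a^+=n+D_0$, and $|D_0|\le\varepsilon n$ because $u_0$ is low. Finally, $\Psi(m_a,Y+z_a)\le m_an^{1/4}Y^{3/4}(1+z_a/Y)$. The proposition follows.
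\end{proof}

\section{Counting pencils: lowering the rank}\label{ranksec}

We now prove $(\mathrm S_n)$. The constant $t_0$ is chosen large first, and $C_0$ last. Corollary \ref{crude} covers bounded $n$, as well as all $t>(\log n)^{4/3}$. So assume that $n$ is large, that $t_0\le t\le(\log n)^{4/3}$, and that $(\mathrm S_m)$ holds for $m<n$.

\subsection{Chains}
A \emph{chain} in a pencil is a tuple $v=(v_1,\dots,v_{p+2})\in\Lambda^{p+2}$ with $Bv_j=Av_{j+1}$ for $j\le p+1$. Its \emph{size} is $\max|v_j|$, and $Z(\Lambda,\rho)$ denotes the number of chains of size at most $\rho$. A chain is \emph{isotropic} if $A(v_j,v_l)=0$ for all $j$ and $l$. It is \emph{degenerate} if $Av_1,\dots,Av_{p+1}$ are linearly dependent. Let $S=\lceil\delta n/2p\rceil$.

\begin{lemma}\label{chain}
Suppose that a pencil has rank between $(1-2\delta)n$ and $n$ and corank at most $S+1$, that
\begin{equation}\label{invariants}
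\omega(\Lambda)+U(\ker A)\le(1+2\delta)Y,\qquad U(\Lambda)\le2\delta npt,
\end{equation}
and that no nonzero vector of $\ker A$ is shorter than $1/e$. Then there is an integer power $\rho$ of $e$ with
\[
\log\rho\le2pt(1+O(\delta))\qquad\text{and}\qquad\log Z(\Lambda,\rho)=O(\delta npt),
\]
such that some nondegenerate isotropic chain has size at most $\rho$.
\end{lemma}

\begin{proof}
The chains form a lattice $\cC$, the kernel of a map $\Lambda^{p+2}\to(\Lambda^\vee)^{p+1}$ of norm at most $2$. If the first nonzero entry of a chain is not $v_1$, then it lies in $\ker A$. Hence $\rk\Lambda\le\rk\cC\le2n$ and $U(\cC)\le U(\Lambda)+(p+1)U(\ker A)$. Minkowski's theorem gives $U(\ker A)=O(S\log n)$, so $U(\cC)=O(\delta npt)$.

Similarly, the last nonzero entry of an element of the kernel of the transposed map lies in $\ker A$. So that kernel has $\omega\ge-(p+1)U(\ker A)$. It is the annihilator of the image, and the rules of Section \ref{countsec} give
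\begin{equation}\label{covol}
\omega(\cC)\le(2p+3)\omega(\Lambda)+(p+1)U(\ker A)+O(pn)\le2npt(1+O(\delta)).
\end{equation}

Next we count degenerate chains. For $(s,s')\ne0$, the map $(v_j)\mapsto(sv_j+s'v_{j+1})$ sends complex chains of any length to chains that are one shorter, and its kernel has dimension at most $S+1$. For $a\in\CC^{p+1}\setminus\{0\}$, the map $v\mapsto\sum a_jAv_j$ is a composite of $p+1$ such maps with $A$. So the degenerate chains form a variety of dimension at most $(p+2)(S+1)+p=O(\delta n)$. It is cut out by minors of degree $p+1$, so its total degree is at most $(p+1)^{2n}$. By Lemma \ref{lattice}(iii), at most $\Xi=\exp(C\delta npt)$ degenerate chains have size at most $e^{3pt}$.

Let $\rho_0$ be the least power of $e$ with $Z(\Lambda,\rho_0)\ge e^n\Xi$. By \eqref{covol} and Lemma \ref{lattice}(ii), $\log\rho_0\le2pt(1+O(\delta))$. Let $\rho$ be the least power of $e$ exceeding $2p^4\rho_0$. It satisfies both of the stated bounds, again by Lemma \ref{lattice}(ii).

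It remains to find the isotropic chain. We diagonalize and then use the pigeonhole principle, in the tradition of Brauer and Schmidt \cite{Sch}. Let $\xi(v,v')$ be the matrix $(A(v_j,v'_l))$. We choose chains $v^1,\dots,v^{p^4}$ of size at most $2\rho_0$, one at a time, so that $\xi(v^a,v^b)=0$ for $a\ne b$ and every nontrivial combination of them with coefficients in $\{0,1,i\}$ is nondegenerate. This is possible. At each stage the pairings with the earlier chains take only $\exp(p^{O(1)})=e^{o(n)}$ values on the chains of size at most $\rho_0$. Taking differences gives at least $e^{n/2}\Xi$ orthogonal candidates, while at most $3^{p^4}\Xi$ are forbidden.

The subset sums of the matrices $\xi(v^a,v^a)$ take at most $\exp(O(p^3t))<2^{p^4}$ values. So there are disjoint sets $P$ and $P'$, not both empty, with the same sum. Since $i^2=-1$, the chain $\sum_Pv^a+i\sum_{P'}v^a$ is isotropic.
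\end{proof}

Given such a chain, let $W\subset\Lambda$ be the saturated sublattice spanned by $v_1,\dots,v_p$. Let $W_1\subset\Lambda^\vee$ be the one spanned by the $\lambda_j=Av_j$ with $j\le p+1$. Then $AW+BW\subset W_1$ and $W\subset W_1^\perp$. So the forms induce a pencil $(A',B')$ on
\[
\Lambda'=W_1^\perp/W,
\]
of rank $\rk\Lambda-2p-1$. We call this a \emph{descent}. Write $y$, $y'$, $\omega$, and $\omega_1$ for $\omega(\Lambda)$, $\omega(\Lambda')$, $\omega(W)$, and $\omega(W_1)$, and put $\eta=1+|\omega|+|\omega_1|$. Since $A$ is an injective contraction on $W$, we have
\begin{equation}\label{easy}
y'-y=\omega_1-\omega\le\log\rho,\qquad\omega\le p\log\rho,\qquad U(\Lambda')\le U(\Lambda)+\omega.
\end{equation}

\begin{lemma}\label{descent}
A descent raises the corank by at most $1$, and it raises $\omega(\Lambda)+U(\ker A)$ by at most $\log^+\rho$. Moreover $\log Z(\Lambda',\rho)\le O(\delta npt)+p^C\eta$.
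\end{lemma}

\begin{proof}
Every nonzero member $M$ of the pencil is injective on $W$, so the form it induces on $(MW)^\perp/W$ has the same corank as $M$. Since $\Lambda'$ is a hyperplane there, the first claim follows.

Let $K'\subset\ker A'$ have preimage $K\subset W_1^\perp$. Then $AW\subset AK\subset W_1$, so $\omega_1\le\omega(AK)+\log^+\rho$. Thus
\[
\omega+\omega(K')=\omega(K)\ge\omega(AK)-U(\ker A)\ge\omega_1-\log^+\rho-U(\ker A),
\]
which is the second claim.

Lift a chain of size at most $\rho$ in $\Lambda'$ to vectors $e_j\in W_1^\perp$ of length at most $(p+1)\rho$. The defects $Be_j-Ae_{j+1}$ lie in $W_1$, so by Lemma \ref{lattice}(ii) they take at most $\exp(p^C\eta)$ values. Two lifts with the same defects differ by a chain in $\Lambda$ of size at most $2(p+1)\rho$. This gives the last claim.
\end{proof}

\begin{lemma}\label{back}
Let $\cX$ be a set of pencils of rank $n_1$, each with a descent as above, and let $\cX'$ be the resulting set of pencils, of rank $n'$. Suppose that $\rho$ and the integer parts of $y$, $y'$, and $\omega$ are fixed. Then
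\[
\ent\cX\le\ent\cX'+n_1y-n'y'+O(\delta npt)+p^C\eta.
\]
\end{lemma}

\begin{proof}
Put $q=p+1$ and unfold along $W\subset W_1^\perp\subset\Lambda$. The graded pieces are $W$, $\Lambda'$, and $W_1^\vee$. The forms consist of the pencil on $\Lambda'$, maps $K_A,K_B:W\to W_1$, two blocks in $\Lambda'^\vee\otimes W_1$, and two symmetric blocks in $W_1\otimes W_1$. The data $(W,W_1,K_A,K_B)$ have mass at most $\exp(p^C\eta)$, by Lemma \ref{lattice}(ii). At the cost of $C^{np}$, we weight the other four blocks by $e^{-\pi n_1|\cdot|^2}$, measured in the orthogonal splitting. By Lemma \ref{lattice}(iv), the symmetric blocks contribute at most $\exp(-4(q+1)\omega_1+p^C)$.

The extension has coordinates $X:\Lambda'\otimes\CC\to W\otimes\CC$ and $X':W_1^\vee\otimes\CC\to\Lambda'\otimes\CC$, uniformly distributed modulo integral maps. They translate the pair of blocks in $\Lambda'^\vee\otimes W_1$ by $(K_AX+A'X',\ K_BX+B'X')$. Apply Poisson summation to this pair, and average over $X$ and $X'$. The result is
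\[
n_1^{-2qn'}e^{4(qy'-n'\omega_1)}\sum_\phi e^{-\pi|\phi|^2/n_1},
\]
where $\phi=(\phi_A,\phi_B)$ runs over the pairs of maps $W_1\to\Lambda'$ with
\[
\phi_AK_A+\phi_BK_B=0\qquad\text{and}\qquad A'\phi_A+B'\phi_B=0.
\]
The first equation says that $\phi_A(\lambda_j)=-\phi_B(\lambda_{j+1})$. Given this, the second says that $(\phi_B\lambda_1,\dots,\phi_B\lambda_q,-\phi_A\lambda_q)$ is a chain in $\Lambda'$. This chain determines $\phi$ and has size at most $|\phi|\rho$. So the sum over $\phi$ is at most $n^{Cn}Z(\Lambda',\rho)$, which Lemma \ref{descent} bounds.

The power of $n_1$ cancels against $\gamma$ in Lemma \ref{unfold}, up to a factor $C^{np}$. After halving, the remaining exponents add up to
\begin{align*}
&(n'+q)\omega+y'+(p+n')\omega_1+2(qy'-n'\omega_1)-2(q+1)\omega_1\\
&\qquad=n_1y-n'y'+2y'+p(\omega_1-\omega)-3\omega_1.
\end{align*}
Since $y'\le2Y=O(\delta npt)$, we are done.
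\end{proof}

\subsection{The induction}
Start with a shallow reduced pencil of rank $n$ with $\omega(\Lambda)\le Y$, and repeat the following until $S$ descents have been made. If a shortest nonzero vector $v$ of $\ker A$ is shorter than $1/e$, \emph{stretch} the norm by a factor $e$ in the direction of $v$. Otherwise, make a descent.

A stretch raises $\omega(\Lambda)$ by $1$. It lowers $U(\Lambda)$ and $U(\ker A)$ by $1$, because both before and after it these maxima are attained at sublattices containing $v$. After the stretch, the length of $v$ is within a factor $e$ of the minimum of $\ker A$, so there are at most $C^S$ possibilities for $v$. By the remark after Lemma \ref{unfold}, a stretch therefore satisfies the inequality of Lemma \ref{back} with error term $O(S)$.

Each descent has $\log\rho\le3pt$. So \eqref{easy} and Lemma \ref{descent} show inductively that the hypotheses of Lemma \ref{chain} hold whenever we need them. Since $U(\Lambda)\ge0$, \eqref{easy} also shows that the number of stretches and the sum of all the $|\omega|$ are $O(\delta npt)$. Since $-U(\Lambda)\le\omega(\Lambda)\le2Y$, the same bound holds for the total variation of $\omega(\Lambda)$, and hence for the sum of all the $\eta$. In particular, the sequence of steps, with the data fixed in Lemma \ref{back}, has only $\exp(n^{1+o(1)})$ possibilities.

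Fix this sequence and add up the inequalities for all the steps. The errors total $O(\delta^2nY)$. The final pencils have rank $n_*=n(1-\delta+O(\delta^2))$, and they satisfy the hypotheses of Proposition \ref{cusp} with $Y_*=Y(1+\delta+O(\delta^2))$. Let $y_0$ and $y_*$ be the initial and final values of $\omega(\Lambda)$. The pencils we started from then satisfy
\[
\ent\le(ny_0-n_*y_*)+n_*y_*+n_*Y_*+(1+O(\delta^2))C_0\Psi(n_*,Y_*)+O(t_0\delta^2nY).
\]
Now $n_*Y_*=nY(1+O(\delta^2))$ and $\Psi(n_*,Y_*)=\Psi(n,Y)(1-\delta/2+O(\delta^2))$. So the right side is at most
\[
2nY+\Psi(n,Y)\Big(C_0\big(1-\tfrac\delta2+O(\delta^2)\big)+O(t_0\delta)\Big).
\]
This proves $(\mathrm S_n)$ when $t_0$, and then $C_0$, is large enough.

\begin{proof}[Proof of Theorem \ref{pencils}]
We may increase $Y$ so that $t\ge t_0$. If $n$ is bounded or $t>(\log n)^{4/3}$, use Corollary \ref{crude}. Otherwise apply the reduced case of Proposition \ref{cusp} for each integer $y\in[0,Y]$.
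\end{proof}

\section{Two-torsion: proof of Theorem \ref{torsion}}\label{torsec}

Let $g\in\cO[x]$ be primitive and squarefree, of degree $n$ and with leading coefficient $g_0$. Let $\theta$ be the image of $x$ in $k[x]/(g)$. We use the following standard facts \cite{W1}. The order $R_g$ has discriminant $\Delta(g)$ and contains $g_0\theta$. The fractional ideal $\fJ=R_g+R_g\theta$ is invertible, with $[\fJ:R_g]=|g_0|^2$. The dual of $R_g$ under the trace to $k$ is $\fJ^{n-2}/g'(\theta)$.

Suppose first that $n\ge3$ is odd. Given an invertible ideal $I$ with $I^2=\beta R_g$, put
\[
\Lambda=I\fJ^{(n-3)/2},\qquad A(u,v)=\Tr\frac{uv}{\beta g'(\theta)},\qquad B(u,v)=A(\theta u,v),
\]
as in \cite{W2}. The dual of $\Lambda$ under $A$ is $\Lambda\fJ$, so both forms are integral and $|\det A|=|g_0|$. They are contractions for the norm
\[
|v|^2=\sum_{g(\alpha)=0}\frac{\max\{1,|\alpha|\}}{|\beta(\alpha)g'(\alpha)|}\,|v(\alpha)|^2,
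\]
and for this norm $\omega(\Lambda)=\frac12\log\mu(g)$.

Since $A^{-1}B=\theta$, this pencil is reduced and has at most $2^n$ automorphisms. Even without its norm, it determines the class of $I$ and, up to a unit, the polynomial $g$. Letting the norm vary between this one and its double, each pair $(g,[I])$ with $\mu(g)\le M$ contributes mass at least $C^{-n^2}$ to Theorem \ref{pencils} with $Y=\frac12\log M+n$. This proves the bound for odd $n\ge3$, with $M^{2n+2}$ in place of $M^{2n+4}$, and with all primitive squarefree $g$ allowed.

If $n$ is even and $g$ is irreducible, then $\Pic(R_{xg})\to\Pic(R_g)$ is surjective, because the target is generated by the primes outside any given finite set. These groups are finite, so $\#\Pic(R_g)[2]\le\#\Pic(R_{xg})[2]$, and we are back in odd degree. The case $n=1$ is trivial.\qed

\section{Large ideals: proof of Theorem \ref{tail}}\label{tailsec}

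We write $P\lesssim Q$ if, for each $\varepsilon>0$, we have $P\le T^{\varepsilon d}Q$ once $d$ and $\cH$ are large in terms of $\varepsilon$. This absorbs the factors $C^{d^2}$, $T^C$, and $(d\log T)^{Cd}$. It also absorbs the exponential in Theorem \ref{torsion} when $n\le d$ and $M\le T^2$.

Suppose $f\in\m^2$ with $\m$ large, and let $\pi$ be the prime of $\cO$ below $\m$. Then $|\pi|>T^{1/100}$, so the residue characteristic exceeds $d$. Let $\ell>d/100$ be the least integer such that $\m$ contains a nonzero polynomial of degree at most $\ell$ and Mahler measure at most $\cH^\ell$. For $1\le j<\min\{\ell,d\}$,
\begin{equation}\label{distinct}
\text{the polynomials $u$ with $\deg u<j$ and $\|u\|\le\cH^j/2d$ are distinct modulo $\m$.}
\end{equation}
There are $\gtrsim\cH^{2j^2}$ of them, so $N\m\gtrsim\cH^{2\min\{\ell,d\}^2}$. Put $\sigma=10^{-5}$.

\subsection{The case $\ell\ge(1-\sigma)d$}
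Here $K=k[x]/(f)$ has small discriminant, and we use small models in the manner of Ellenberg--Venkatesh \cite{EV} and Couveignes \cite{Cou}. The index of $R_f$ in the maximal order is at least $N\m$, so the absolute discriminant satisfies $|d_K|\lesssim T^{8\sigma d}$. By \cite[Proposition 1]{Cou}, a number field of degree $N$ has $N$ independent integers whose conjugates all have absolute value at most $|d_K|^{2/N}$. For us $N=2d$, and this bound is at most $T^{9\sigma}$.

Let $\theta$ be the root of $f$ in $K$, and put $J=100$ and $a=\lfloor d/J\rfloor$. For generic $\beta\in K\otimes_k\CC$, the monomials $\theta^j\beta^l$ with $j<a$ and $l<J$ are independent. Indeed, this holds if $\beta$ takes $J$ distinct values, each at $a$ or more roots of $f$. The condition is the nonvanishing of a minor of degree at most $dJ$. So it holds for some integer $\beta\in K$ with conjugates of absolute value at most $T^{10\sigma}$.

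If $F\in\cO[x,y]$ has $\deg_xF<4a$ and $F(\theta,\beta)\ne0$, then by the product formula some conjugate of $|F(\theta,\beta)|/\max\{1,|\theta|\}^{4a}$ is at least $\mu(f)^{-4/J}$. Since $3d\le4aJ\le4d$, the pigeonhole principle gives nonzero $F,G\in\cO[x,y]$ vanishing at $(\theta,\beta)$, with coefficients at most $2T^{20J\sigma+3/J}=2T^{1/20}$, and with
\[
\deg_xF<a,\quad\deg_yF<4J,\qquad\deg_xG<4a,\quad\deg_yG<J.
\]
By the choice of $\beta$, an irreducible factor of $F$ vanishing at $(\theta,\beta)$ has degree at least $J$ in $y$. It is therefore coprime to $G$. So by B\'ezout's theorem the pair $(F,G)$ leaves $O(d)$ choices for $f$. There are at most $(CT^{1/20})^{16d}$ pairs, so at most $T^d$ polynomials $f$ arise in this case.

\subsection{The case $\ell<(1-\sigma)d$}
Among the nonzero elements of $\m$ with degree at most $\ell$ and Mahler measure at most $\cH^\ell$, choose $g_1$ irreducible and of least degree.

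If $g_1$ is constant, then $|\pi|\le T$, and $f$ is divisible modulo $\pi$ by the square of the polynomial defining $\m$. There are $\lesssim T^{2d}/N\m^2$ such $f$. For a given $\pi$ and residue degree, there are at most $N\m$ ideals. So the total is $\lesssim T^{2d}\cH^{-2\ell^2}$, which is acceptable.

Otherwise $g_1$ is primitive. Let $j$ be the multiplicity of the point $\m$ as a root of $g_1$ modulo $\pi$, and let $g\in\m$ be an irreducible factor of $g_1^{(j-1)}/(j-1)!$. Put $n=\deg g$ and $M=\mu(g)$. Then $1\le n\le\ell$ and $M\le C^d\cH^\ell$. The point is a simple root of $g$ modulo $\pi$, so $g\notin\m^2$, and $\m$ defines an invertible prime ideal of $R_g$. By the choice of $g_1$,
\begin{equation}\label{minimal}
\text{every nonzero $a\in\m$ with $\deg a<n$ has $\|a\|>C^{-d}M$.}
\end{equation}
We may fix $n$ and $\ell$, and fix $M$, $N=N\m$, and $R=|\Res(f,g)|^2\ne0$ up to a factor of $2$. We now use the notation of Section \ref{torsec}, so that $\theta$ is a root of $g$.

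\begin{lemma}\label{onG}
Given $g$, the number of possible pairs $(\m,f(\theta))$ is
\[
\lesssim\#\Pic(R_g)[2]\cdot T^{2n}M^{2d-2n}/N.
\]
\end{lemma}

\begin{proof}
Write $f(\theta)\fJ^{-d}=\m^2\fa$, where $\fa\subset R_g$ is invertible and has norm $\asymp R/N^2$. The reciprocal norms of the invertible ideals of the completion at $\mathfrak p$ sum to $(1-N\mathfrak p^{-1})^{-1}$, as one sees by computing the Haar measure of their sets of generators. At most $2n$ primes of $R_g$ lie over each rational prime. So $R_g$ has at most $X(C\log3X)^{2n}$ invertible ideals of norm at most $X$, and there are $\lesssim R/N^2$ choices of $\fa$.

Fix $\fa$. There are at most $\#\Pic(R_g)[2]$ choices for the class of $\m$, and at most $2^n$ classes of units modulo squares. Once these are fixed, any two of our pairs are related by
\begin{equation}\label{xi}
\m=\xi\m_0,\qquad f(\theta)=\xi^2f_0(\theta),\qquad\xi\in k(\theta).
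\end{equation}

We now make a similar subdivision at the infinite place, in a way that is not harmed by close roots of $g$. By Chebyshev's bound for monic polynomials on an interval, there is an $r\in[1,2]$ such that $|g|\ge C^{-n}M$ on the circle $|z|=r$. Let $\cB\subset\CC^n$ be the set of vectors of values at the roots of $g$ of the functions that are holomorphic, and at most $1$ in absolute value, on the complement of this circle in the Riemann sphere. This is the unit ball of an algebra norm on $\CC^n$.

Attach to $f$ the element $F\in\cB$ given by $f/(C^dT)$ inside the circle and by $f/(C^dTz^d)$ outside it. Multiplication by $F$ scales volumes by a factor $\gtrsim R/(T^{2n}M^{2d})$. So a maximal disjoint family of sets $F_j(1+\cB/10)\subset2\cB$ has $\lesssim T^{2n}M^{2d}/R$ members. Every $F$ has $F/F_j\in1+\cB/4$ for some $j$. The binomial series then gives a square root of $F/F_j$ in $1+\cB/4$. After fixing $j$ and one of $2^n$ patterns of signs, we may therefore assume that $\xi\in2\cB$ in \eqref{xi}.

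It remains to count such $\xi$, with $(\m_0,f_0)$ fixed. Let $\mathcal L$ be the intersection of $\m_0$ with the $\cO$-span of $1,x,\dots,x^{n-2},g_0x^{n-1}$. It has index $O(N)$ in that span. For $a\in\mathcal L$ we have $\xi a(\theta)\in\fJ^{n-2}$. So $a\mapsto\Tr(\xi a(\theta)/g'(\theta))$ is an element of $\mathcal L^\vee$, and it determines $\xi$. Evaluate the trace by residues, inside and outside the circle. We find that this functional is at most $C^n/M$ on $x^j$ for $j\le n-2$, and at most $C^n$ on $g_0x^{n-1}$.

Rescale the first $n-1$ coordinates by $C^d/M$. By \eqref{minimal}, $\mathcal L$ now has no nonzero vector shorter than $1$, while our functionals have length at most $C^d$. By Lemma \ref{lattice}(i) and (ii), there are $\lesssim NM^{-2n}$ of them. The lemma follows on multiplying the counts.
\end{proof}

Two polynomials with the same $(g,\m,f(\theta))$ differ by $gu$, where $\deg u\le d-n$ and $\|u\|\le C^dT/M$. Since $gu\in\m^2$ and $g\notin\m^2$, we have $u\in\m$. Translating by the polynomials in \eqref{distinct}, with $j=\min\{\ell,d-\ell\}-1$, shows that there are $\lesssim(T/M)^{2(d-n)}\cH^{-2j^2}$ such $u$. Now sum Lemma \ref{onG} over $g$, using Theorem \ref{torsion}. The number of $f$ is
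\[
\lesssim M^{2n}\cdot\frac{T^{2n}M^{2d-2n}}N\cdot\Big(\frac TM\Big)^{2(d-n)}\cH^{-2j^2}=T^{2d}\cdot\frac{M^{2n}}N\cdot\cH^{-2j^2}\lesssim T^{2d}\cH^{-2j^2},
\]
because $M^{2n}\lesssim\cH^{2\ell^2}\lesssim N$. Since $j\ge\sigma d-1$, this proves Theorem \ref{tail}.\qed

\section{Reducible polynomials and small ideals}\label{smallsec}

Let $Q$ be the set of polynomials $f_*+x^\epsilon F$ given by the lattice points in one cube of Section \ref{starsec}, and assume that all of them have $\mu(f)\le T$. Call an irreducible $h\in\cO[x]$ \emph{small} if $\deg h\le d/100$ and $\mu(h)\le T^{1/99}$. Call a maximal ideal of $\cO[x]$ \emph{small} if it contains a small polynomial. Every other maximal ideal is large in the sense of Theorem \ref{tail}, applied with $2^dT$ in place of $T$.

Let $m=\lfloor d/10\rfloor$ and $V=T^{1/10}$. Let $\cV$ be the set of polynomials in $\cO[x]$ of degree at most $m$ whose coefficients have real and imaginary parts in $[0,V]$. Let $r(h)$ be the number of classes modulo $h$ that meet $\cV$.

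\begin{lemma}\label{residues}
The sum of $1/r(h)$ over the nonconstant small $h$ is at most $1/V$.
\end{lemma}

\begin{proof}
Let $n=\deg h$. The multiples of $h$ of degree at most $m$ form a lattice of rank $m-n+1$. Its basis $x^jh$ is much shorter than $V$. Its Gram--Schmidt lengths are at least $\mu(h)$, since Mahler measure is at most the $\ell^2$ norm. Comparing volumes, each class contains at most $(CV/\mu(h))^{2(m-n+1)}$ elements of $\cV$. Thus $r(h)\ge C^{-d}V^{2n}\mu(h)^{2(m-n+1)}$. At most $(2^{n+2}M)^{2n+2}$ polynomials of degree $n$ have Mahler measure at most $M$. So the sum is at most $\sum_{n\ge1}(C^d/V^2)^n\le1/V$.
\end{proof}

The next proof is a switching argument in the spirit of the sieve of Ekedahl and Poonen \cite{Poo}.

\begin{proposition}\label{small}
Outside a subset of $Q$ of density $O(T^{-c})$, the following hold. The polynomial $f$ has degree $d$, is divisible by no nonconstant small $h$, and is divisible by no prime $\pi$ with $|\pi|>V$. If $f$ is irreducible, then $R_f$ is regular at every small ideal and every point at infinity lying over such a prime.
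\end{proposition}

\begin{proof}
Except on a set of density $O(T^{-c})$, the two end coefficients of $f$ are nonzero, and neither shares a prime factor $|\pi|>V$ with its neighbor. This deals with the degree, with prime divisors of $f$, with the points at infinity, and with the ideals containing $x$. So assume below that $x\notin\m$ and $x\nmid h$.

The polynomials $f+xv$, with $f\in Q$, $\deg v\le d/2$, and $\|v\|\le T^{1/3}$, number at most $2\#Q$. Translating by $xu$ for $u\in\cV$ thus shows that at most $2\#Q/r(h)$ members of $Q$ are divisible by $h$. Now apply Lemma \ref{residues}.

Suppose next that $f\in\m^2$ is irreducible, where $\m$ lies over a prime $|\pi|>V$ and contains the small polynomial $h$. Then $h$ is nonconstant. There are two cases.

\emph{Case 1: $\m$ contains some $h_2\in\cV-\cV$ that is not divisible by $h$.} Write $\pi=ah^2+bh_2^2$, with $a,b\in k[x]$ of minimal degrees. Round the coefficients of $a$ and $b$ to $\cO$, and subtract the resulting combination from $\pi$. We get a polynomial $v\equiv\pi\pmod{\m^2}$ with $\deg v\le d/4$ and $\|v\|\le T^{0.21}$. Fix one such $v$ for each $\m$.

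Consider $F=f+jxv$ for the integers $1\le j\le V$. For all but $O(d)$ values of $j$, we have $\Delta(F)\ne0$ and $\pi\nmid F$. Such an $F$ has a multiple root at $\m$ modulo $\pi$, so it leaves $O(d^2\log T)$ choices for $\m$. Then $F\equiv j\pi x\pmod{\m^2}$ determines $j$, and hence $f$. So these $f$ have density $O(d^2(\log T)/V)$.

\emph{Case 2: there is no such $h_2$.} Then $h'\notin\m$, so $h\notin\m^2$. Also, representatives $u\in\cV$ of the $r(h)$ classes are distinct modulo $\m$. Fix $h$ and consider $F=f+xhu$. The ideal $\m$ contains $F$ and $h$, whose resultant is nonzero, so $F$ leaves $O(d^2\log T)$ choices for $\m$. Then $F\equiv xhu\pmod{\m^2}$ determines $u$, and hence $f$. So these $f$ have density $O(d^2(\log T)/r(h))$, and we sum over $h$ by Lemma \ref{residues}.
\end{proof}

\begin{lemma}\label{reducible}
At most $T^{(2-c)d}$ primitive reducible $f$ of degree $d$ with $\mu(f)\le T$ have no small factor.
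\end{lemma}

\begin{proof}
Take an irreducible factor of degree $n\le d/2$ and Mahler measure $\asymp M$. The number of $f$ is $\lesssim M^{2n}(T/M)^{2(d-n)}=T^{2d}\cdot T^{-2n}M^{-2(d-2n)}$. Either $n>d/100$ or $M\gg T^{1/99}$, and in both cases we save a factor $T^{cd}$.
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollary \ref{bertini}}\label{finalsec}

Let $X$ be $\PP^1$, $\mathbb A^1$, or $\mathbb G_m$ over $\cO$, according to the three cases in \eqref{slices}. The divisor of $f$, viewed as a binary form of degree $d$, lies in $X$. Say that $f$ is \emph{good} at $\pi$ if $\pi\nmid f$ and this divisor is regular at all points over $\pi$. This depends only on $f$ modulo $\pi^2$. The following local calculation is essentially due to Lenstra and Poonen.

\begin{lemma}\label{local}
Let $q=N\pi$, and let $X_\pi$ be the fiber of $X$ over $\pi$. The density of good polynomials modulo $\pi^2$ is $\zeta_{X_\pi}(3)^{-1}+O(q^{-d/3})=1-O(q^{-2})$.
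\end{lemma}

\begin{proof}
Use inclusion--exclusion over the sets $E$ of closed points of $X_\pi$ at which $f$ is singular. There are $O(q^j)$ such sets of total degree $j$. If $2j<d$, then the free coefficients surject onto the $q^{3j}$ residue classes modulo $\prod_{\m\in E}\m^2$. So $f$ is singular along $E$ with probability $q^{-3j}$, and requiring $\pi\nmid f$ changes this by at most $q^{-d-1-j}$. If $\pi\nmid f$, then $2j>d$ is impossible. If $2j=d$, then $f$ is a constant times a square modulo $\pi$ and determines $E$; this has probability $O(q^{2-d/2})$. Finally, $\sum_E(-1)^{\#E}q^{-3j}=\zeta_{X_\pi}(3)^{-1}$, and the terms with $2j\ge d$ contribute $O(q^{-d})$ to this sum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{cubes}, at the cost of an error $O(d^{-1/2})$, we may restrict attention to the cubes $Q$ contained in $\mathcal S(T)$. Together they contain at least $d^{-d}T^{2d-2}$ lattice points. So the exceptional polynomials in Theorem \ref{tail} and Lemma \ref{reducible} are negligible.

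The product of $\pi^2$ over $N\pi\le d$ has absolute value at most $C^d$. So each $Q$ is equidistributed modulo this product, with relative error $O(T^{-c})$. It is also equidistributed, with the same error, modulo each $\pi^2$ with $|\pi|\le V$. By Lemma \ref{local}, the proportion of $Q$ that is good at every $|\pi|\le V$ is therefore $\zeta_X(3)^{-1}+O(1/d)$. The proportion divisible by some such $\pi$ is $O(2^{-d})$.

By Proposition \ref{small} and Lemma \ref{reducible}, all but a proportion $O(1/d)$ of our polynomials are irreducible of degree $d$. By Proposition \ref{small} and Theorem \ref{tail}, all but a proportion $O(T^{-c})$ of the irreducible ones are good at every $|\pi|>V$. An order is maximal exactly when it is regular, so $R_f$ is maximal with probability $\zeta_X(3)^{-1}+O(d^{-1/2})$. Each irreducible polynomial has $d$ roots. Each $\alpha$ arises from four polynomials in the first case of \eqref{slices}, and from one in the others. The theorem follows.
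\end{proof}

\begin{proof}[Proof of Corollary \ref{bertini}]
The cubes meeting the boundary of the ball lie between its dilates by $1\pm O(dT^{-1/2})$, so they are negligible. Every polynomial in the ball has $\mu(f)\le T$. So the preceding proof applies to the remaining cubes, with $X=\PP^1$.
\end{proof}

\end{document}
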